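# Fully Dynamic All-Pairs Min Cuts on Directed Planar Graphs in Almost Square-Root Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the all-pairs minimum cut problem on *directed* plane graphs under edge insertions, edge deletions and capacity changes. We give a deterministic $(1+\varepsilon)$-approximate data structure with update and query time $n^{1/2+o(1)}/\varepsilon^{O(1)}$. The best previous bound, due to Karczmarz, was $\tilde O(n^{6/7})$ and covered capacity changes only. Our exponent matches the best published one for dynamic reachability in plane digraphs, which only decides whether the cut value is positive.

The undirected problem is solved with small planar emulators, which do not exist for digraphs. Our main tool recompresses a *non-planar* emulator in almost linear time, using only the Monge property of the distances it approximates. We extend this tool to annuli while preserving winding numbers exactly.

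## 1 Introduction

In the dynamic all-pairs minimum cut problem, a capacitated plane digraph $G$ is subject to the following operations.

- **Updates:** change a capacity, delete an edge, or insert an edge between two specified corners of a face.
- **Queries:** given vertices $s$ and $t$, report the value $\lambda(s,t)$ of a minimum $s$-$t$ cut, which is also the maximum flow value.

We view $G$ as a simple connected plane graph whose edges have one capacity in each direction. Capacities may be zero. To keep $G$ connected, a bridge is removed by setting both its capacities to zero.

For undirected graphs, exact answers take $\tilde O(n^{2/3})$ time per operation [INSW11]. Filtser, Goranci, Momeni, Patel and Probst Gutenberg [FGMPP26] recently obtained a $(1+\varepsilon)$-approximation in $n^{o(1)}$ time, and they point out how little is known in the directed case. There, Karczmarz [Kar24] supports capacity changes and $(1+\varepsilon)$-approximate queries in $\tilde O(n^{6/7})$ time for constant $\varepsilon$. Even for one fixed pair $s,t$, the best bound is $\tilde O(n^{2/3})$ [Kar21].

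Since $\lambda(s,t)>0$ exactly when $s$ reaches $t$, the directed problem contains dynamic reachability. The best published online bound for that problem in plane digraphs is $\tilde O(\sqrt n)$, by Diks and Sankowski [DS07]; see [KW26] for a recent account. This suggests the following question.

> *Can approximate minimum cuts in a dynamic plane digraph be maintained as fast as reachability?*

Our main result reaches the Diks–Sankowski bound up to subpolynomial factors.

**Theorem 1.1.** *Let $G$ be an $n$-vertex plane digraph with integer capacities in $[0,n^{O(1)}]$, and let $0<\varepsilon<1$. There is a deterministic data structure that supports the updates above and, given $s\ne t$, returns an integer between $\lambda(s,t)$ and $(1+\varepsilon)\lambda(s,t)$. Initialization takes $n^{1+o(1)}/\varepsilon^{O(1)}$ time, and each operation takes $n^{1/2+o(1)}/\varepsilon^{O(1)}$ time. The bound is worst-case for queries and capacity changes, and amortized for insertions and deletions.*

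Taking $\varepsilon=1/(k+1)$ gives $\min\{\lambda(s,t),k\}$ exactly, in $n^{1/2+o(1)}k^{O(1)}$ time per operation.

**Remark 1.2.** We do not obtain the subpolynomial time known for undirected graphs. Any exponent below $1/2$ would also improve on [DS07]. Our data structure reports cut values, not cut edges.

**Recompressing non-planar emulators.** The undirected algorithms [CKT22, FGPP24, FGMPP26] repeatedly replace a planar graph by a smaller planar graph. This is impossible for digraphs, where a planar graph preserving just reachability among $k$ terminals may need $\Omega(k^2)$ vertices [KW26]. Small non-planar emulators follow from Thorup's oracle [Tho04], but his construction needs a planar input, so it cannot be applied to its own output. We remove this obstacle for terminals on a face.

**Theorem 1.3.** *There is $\kappa=2^{O(\log^{1/3}n)}$ with the following property. Let $\delta\le1/\kappa$, and let $\Gamma$ be a strongly connected $n$-vertex plane digraph with integer lengths in $[1/\delta,n^{O(1)}]$ and $k$ terminals on one face. Suppose we are given only the cyclic order of the terminals and an arbitrary digraph $H$ with $d_\Gamma\le d_H\le(1+\delta)d_\Gamma$ on terminal pairs. Then in $|H|n^{o(1)}/\delta^2$ time we can compute a digraph $H'$ of size $kn^{o(1)}/\delta$ with $d_\Gamma\le d_{H'}\le(1+\kappa\delta)d_\Gamma$ on terminal pairs.*

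### 1.1 Related Works

**Directed planar flows.** A maximum flow in a planar digraph can be computed in $O(n\log n)$ time [BK09]. Like [Kar21, Kar24], we use the classical reduction to negative cycles in the dual; see [MN95, Eri10]. The cyclic cover in Section 4.3 also appears in [Eri10]. The bottleneck in [Kar24] is working with dense distance graphs. We use sparse graphs instead, to which general negative-cycle algorithms apply.

**Emulators.** Recomputing sparse certificates along a separator hierarchy is the strategy of [DS07], which builds on [Sub93]. Splitting the distances on a face into Monge blocks is due to Fakcharoenphol and Rao [FR06], and treating distance scales separately is as in [Tho04]. Sparse emulators for unit-Monge matrices were given in [CGMW18]. Karczmarz and Włodarczyk [KW26] recompress non-planar reachability emulators by a different method, based on VC dimension.

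**Decompositions.** Our hierarchy combines Miller's separators [Mil86] with breadth-first layering, as in [Bak94, KMS13]. Triangulating faces by balanced trees follows Goodrich and Tamassia [GT97].

## 2 Technical Overview

### 2.1 Static Emulators

Distances between two disjoint intervals of a face form a Monge matrix. Split its columns into groups. Suppose two rows have nearly the same difference at both ends of a group. Then they have nearly that difference on the whole group, so one row represents both. A few runs of Dijkstra's algorithm therefore settle all rows that are close to both ends of the group.

For the remaining rows we recurse on the part of $H$ that they can use. Although $H$ is not planar, each of its vertices survives in at most two groups. A second pruning argument lets us process all pairs of intervals together.

### 2.2 Dynamic All-Pairs $s$-$t$ Min-Cut

A directed minimum cut is a shortest dual cycle with winding number $1$ around $s$ relative to $t$. In undirected graphs only the parity of the winding number matters, which is why the patterns of [FGMPP26] suffice. Here we need its integer value.

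We decompose the graph into disks and annuli, each with $n^{1/2+o(1)}$ boundary edges. Winding numbers matter only in annuli. There they can be very large, but a shortest-path potential confines each relevant path to a few copies of every vertex in the cyclic cover.

An update recomputes the emulators along a few root paths of the hierarchy. A query joins the emulators hanging off two root paths and searches for a negative cycle.

## 3 Preliminaries

**Parameters.** We assume that $n$ exceeds a constant. We also assume $\varepsilon\ge1/n$, since otherwise we can run [BK09] at each query. Set
$$\rho=2^{\lceil\log^{2/3}n\rceil},\qquad \ell=\lceil3\log^{1/3}n\rceil,\qquad \kappa=36\cdot585^{\ell},\qquad Z=\lceil12\kappa^{2\ell}/\varepsilon\rceil .$$
Then $\rho^\ell\ge n^3$. The notation $O^*(\cdot)$ hides factors $2^{O(\log^{2/3}n)}\varepsilon^{-O(1)}$, so $\rho$, $\kappa$ and $Z$ are all $O^*(1)$. We write $|H|$ for the number of vertices and arcs of $H$. Lengths are nonnegative, polynomially bounded integers unless stated otherwise.

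We use two known results.

**Theorem 3.1** ([HJS25]; see also [Li25]). *Given a digraph $H$ with polynomially bounded, possibly negative integer lengths, one can deterministically find a negative cycle or compute all distances from a source in $\tilde O(|H|)$ time.*

**Theorem 3.2** ([Mil86]). *Let a 2-connected plane triangulation with $N$ faces have face weights, none exceeding $2/3$ of the total. In $O(N)$ time one can find a simple cycle of length $O(\sqrt N)$ with at most $2/3$ of the weight on each side.*

**Pieces.** We maintain a triangulation $T\supseteq G$ of the sphere with $O(n)$ triangles (Section 5.1). Its extra edges have capacity zero, so cut values are unchanged.

A *piece* is a set of triangles of $T$ together with a set of *glued* edges, each shared by two of these triangles. Gluing along exactly those edges produces a surface. The unglued triangle sides are the *ports*, and they form the boundary cycles of the surface. A piece is *flat* if all its components are disks. It is a *ring* if each component is a disk or an annulus.

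**The dual network.** For a piece $X$, define a plane digraph $X^*$ as follows.

- Each triangle contributes a center and three side vertices. The center is joined to each side vertex by arcs of length $Z$ in both directions.
- Each glued edge $uv$ contributes two opposite arcs between its two side vertices. The arc with $u$ on its left is *dual to* $(u,v)$ and has length $Z+S\cdot c(u,v)$, where $c$ denotes capacity.

The network $T^*$ is obtained by gluing all edges. The scale $S=n^{O(1)}$ is a fixed integer that is always at least $4Z|V(T^*)|/\varepsilon$. We identify ports with their side vertices. Each connected component of $X^*$ is strongly connected, and the ports of a boundary cycle lie on one face.

Fix a walk from $s$ to $t$ in $T$. For each of its steps $(u,v)$, add $1$ to the label $\pi$ of the arc dual to $(u,v)$ and subtract $1$ from the label of the opposite arc. Extend $\pi$ additively to walks. Let $\lambda^*$ be the minimum of $\operatorname{len}(C)/\pi(C)$ over closed walks $C$ in $T^*$ with $\pi(C)>0$.

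**Lemma 3.3.** *The value $\lambda^*$ is attained by a simple cycle with $\pi=1$, and $S\lambda(s,t)\le\lambda^*\le S(\lambda(s,t)+\varepsilon/4)$.*

*Proof.* A simple cycle has $\pi\in\{0,\pm1\}$, with $\pi=1$ exactly when $s$ is on its left and $t$ on its right. Closed walks decompose into simple cycles, which gives the first claim. A simple cycle with $\pi=1$ contains the duals of all pairs $(u,v)$ leaving its left side, which gives the lower bound. Conversely, some minimum cut has both sides connected in $T$. Its dual is a simple cycle of length at most $S\lambda(s,t)+Z|V(T^*)|$. ∎

**Emulators.** A *$\delta$-emulator* of $X$ is a digraph $H$ containing the ports of $X$ such that $d_{X^*}\le d_H\le(1+\delta)d_{X^*}$ on all pairs of ports. Suppose $X$ is glued from smaller pieces. Then the union of their $\delta$-emulators and the arcs of the newly glued edges is a $\delta$-emulator of $X$, as one sees by splitting walks at ports.

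A *star* is a new vertex with arcs of length $a(i)$ from some sources $i$ and arcs of length $b(j)$ to some targets $j$. If all sums $a(i)+b(j)$ are nonnegative, moving a constant from $a$ to $b$ makes all its lengths nonnegative. We do this without further mention.

**The Monge property.** A matrix is *Monge* if $M[i,j]+M[i',j']\le M[i,j']+M[i',j]$ for $i\le i'$ and $j\le j'$. Suppose terminals are numbered in order along a face. Paths with interleaved ends must meet, so their distances satisfy
$$M[i,j]+M[i',j']\le M[i',j]+M[i,j']\qquad(i'\le i<j\le j').\tag{1}$$

## 4 Static Emulators

Let $M$ be a finite nonnegative function on certain source–target pairs. A digraph $H$ is *sound* if $d_H\ge M$ on these pairs. It is *$(\tau,\eta)$-faithful* if it is sound and $d_H\le M+\eta$ whenever $M\le\tau$.

In Lemmas 4.1 and 4.2 we attach pendant source and target copies of the terminals by arcs of length zero. Thus no walk passes through a source or a target.

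### 4.1 Monge Matrices

**Lemma 4.1.** *Let $M$ be a Monge matrix on $I\times J$ with $|J|\le\rho^\ell$, and let $1\le\eta\le D$. From a $(9^\ell D,\eta)$-faithful digraph $H$ we can compute a $(D,9\eta)$-faithful collection of stars. It has size $O^*((|I|+|J|)D/\eta)$, and the time is $O^*(|H|D/\eta)$.*

*Proof.* The algorithm is recursive. A call $(I,J,H)$ at depth $h$ has parameter $\tau=9^{\ell-1-h}D$, and its graph is $(9\tau,\eta)$-faithful. Write $d=d_H$.

Discard all columns $j$ with $d(I,j)>2\tau$; they contain no entry at most $\tau$. If $j$ is a remaining column and $p\le j\le q$, then every row $i$ satisfies
$$M[i,j]\le\max\{M[i,p],M[i,q]\}+2\tau.\tag{2}$$
To see this, take a row $i'$ with $M[i',j]\le2\tau$. Apply the Monge inequality to rows $i,i'$, using columns $j,q$ if $i\le i'$ and columns $p,j$ otherwise.

Split the remaining columns evenly into at most $\rho$ consecutive groups. Fix a group $J_g$ with first column $p$ and last column $q$. Call a row $i$ *settled* if $d(i,p)$ and $d(i,q)$ are both at most $7\tau$.

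*Settled rows.* Put the settled rows into $O(\tau/\eta)$ buckets according to $\lfloor(d(i,p)-d(i,q))/\eta\rfloor$. In each bucket choose a row $r$, and output the star from the bucket to $J_g$ with
$$a(i)=d(i,p),\qquad b(j)=d(r,j)-d(r,p)+4\eta .$$
By (2), $M[r,j]\le9\tau$. So every distance used here exceeds the corresponding entry of $M$ by at most $\eta$.

The function $j\mapsto M[i,j]-M[r,j]$ is monotone, and its values at $p$ and $q$ differ by at most $3\eta$. Hence $M[i,j]$ is within $3\eta$ of $M[i,p]+M[r,j]-M[r,p]$. It follows that
$$M[i,j]\le a(i)+b(j)\le M[i,j]+9\eta .$$

*Unsettled rows.* Let $H_g$ be the union of all walks of length at most $2\tau$ from unsettled rows to $J_g$. It contains a shortest $H$-path for every entry at most $\tau$ in those rows and columns. So it is $(\tau,\eta)$-faithful, and we recurse on the unsettled rows and the columns of $J_g$ that it contains. At depth $\ell-1$ the groups are single columns and $H_g$ is empty.

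*Overlap.* Suppose a vertex $v$ lies in $H_f$, $H_g$ and $H_{f'}$ with $f<g<f'$. Some row $i$ that is unsettled for $g$ reaches $v$ within $2\tau$. It therefore reaches a column of $J_f$ and a column of $J_{f'}$ within $4\tau$. By (2), its entries at both ends of $J_g$ are at most $6\tau$. So it is settled for $g$, a contradiction.

Thus every vertex, arc and row occurs in at most $2^h$ calls at depth $h$, and every column occurs in at most one. A call makes $O(\rho\tau/\eta)$ runs of Dijkstra's algorithm. It puts each row in at most $\rho$ stars and each column in $O(\tau/\eta)$ stars. The bounds follow. ∎

### 4.2 The One-Hole Case

The distances on a face split into many Monge blocks, and we cannot afford to run Lemma 4.1 on all of $H$ for each. We first give every interval of terminals its own graph.

Consider at most $\rho^\ell$ ordered terminals, each of which is a source, a target or both. Their *interval tree* is obtained by recursively splitting them evenly into at most $\rho$ intervals.

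**Lemma 4.2.** *Let $M$ be defined on source–target pairs $i<j$ and satisfy (1), and let $\eta\ge1$ and $D\ge5^\ell\eta$. Given a $(13^\ell D,\eta)$-faithful digraph $H$, we can compute for every interval $P$ of the tree a digraph $H_P$ that is $(D,5^\ell\eta)$-faithful on pairs in $P$. The total size and time are $O^*(|H|D/\eta)$.*

*Proof.* We work top-down. Suppose $H_P$ is $(13\tau,\eta')$-faithful with $\eta'\le\tau$, and write $d=d_{H_P}$. For each child $g$ of $P$ we construct a $(\tau,5\eta')$-faithful graph $H_g$.

A vertex $y$ is *near* $g$ if $d(g,y)\le2\tau$ and $d(y,g)\le2\tau$. It is a *middle* vertex of $g$ if it is also near an earlier sibling and a later sibling of $g$. If $g$ has no middle vertex, let $H_g$ be induced by the vertices near $g$ and the terminals of $g$.

Otherwise, call a pair $p'<g<q'$ in $P$ a *bridge* if $d(p',q')\le4\tau$. A middle vertex yields a bridge. Let $p$ be the largest left end of a bridge and $q$ the smallest right end. By (1), $M[p,q]\le8\tau$. Define
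$$I_g=\{i\in g:d(i,q)\le13\tau\},\qquad J_g=\{j\in g:d(p,j)\le13\tau\},$$
$$a(i)=d(i,q),\qquad b(j)=d(p,j)-d(p,q)+\eta',$$
$$E_{p,q}(i,j)=M[i,q]+M[p,j]-M[p,q].$$
On $I_g\times J_g$ we have $E_{p,q}\le a+b\le E_{p,q}+3\eta'$. For $i<j$, (1) gives $M[i,j]\le E_{p,q}(i,j)$.

We may therefore add stars that give length $a(i)+b(j)$ to exactly the pairs $i<j$ in $I_g\times J_g$. One star for each pair of sibling dyadic intervals suffices, for a total size of $O(|g|\log n)$.

The graph $H_g$ consists of these stars, the terminals of $g$, and the subgraph induced by the *kept* vertices. Every vertex near $g$ is kept, except that a middle vertex $y$ is kept only if
$$\min_{i\in I_g}\big(d(i,y)-a(i)\big)+\min_{j\in J_g}\big(d(y,j)-b(j)\big)<-4\eta'.\tag{3}$$
All of this takes $O(1)$ runs of Dijkstra's algorithm per child.

*Faithfulness.* Let $i<j$ lie in $g$ with $M[i,j]\le\tau$. Take a shortest $i$-$j$ path in $H_P$. All its vertices are near $g$, and if all are kept we are done.

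Otherwise it contains a middle vertex $y$ violating (3). There is a bridge $(p',q')$ through $y$ with $M[i,q']\le4\tau$ and $M[p',j]\le4\tau$. Since $p'\le p$ and $q\le q'$, (1) gives $M[i,q]\le12\tau$ and $M[p,j]\le12\tau$. Hence $i\in I_g$ and $j\in J_g$. The failure of (3) now gives
$$a(i)+b(j)\le d(i,j)+4\eta'\le M[i,j]+5\eta'.$$

*Overlap.* Let $H^+$ be $H$ together with all added stars. It is sound and contains every $H_g$. Fix a vertex $y$, and let $\alpha(i)$ and $\beta(j)$ be the distances to and from $y$ in $H^+$.

Let $g_1<\dots<g_m$ be all intervals of one depth in which $y$ is kept as a middle vertex. They need not have the same parent. Let $(p_r,q_r)$ be the pair chosen for $g_r$. By (3), there are $i_r,j_r\in g_r$ with
$$\alpha(i_r)+\beta(j_r)<E_{p_r,q_r}(i_r,j_r)-\eta'\le 26\tau.\tag{4}$$

Let $q_0$ be the last target with $\beta(q_0)\le2\tau$. Then $q_r\le q_0$ for every $r$. Also $i_{r-2}<p_r$ for $r\ge3$. Indeed, $g_{r-1}$ either lies to the left of the parent of $g_r$, or it is a sibling of $g_r$ that contains the left end of a bridge.

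For $p'\le p<i,j<q\le q'$, two applications of (1) give
$$M[i,q]+M[p,q']\le M[p,q]+M[i,q'],\qquad M[p,j]+M[p',q']\le M[p',j]+M[p,q'].$$
Adding them shows $E_{p,q}(i,j)\le E_{p',q'}(i,j)$. So (4) remains true with $(p_r,q_r)$ replaced by $(i_{r-2},q_0)$ in its first inequality. Soundness gives $M[i_{r-2},j_r]\le\alpha(i_{r-2})+\beta(j_r)$, and we obtain
$$\alpha(i_r)-M[i_r,q_0]<\alpha(i_{r-2})-M[i_{r-2},q_0]-\eta'.$$
These quantities lie in $[-2\tau,26\tau]$, so $m=O(\tau/\eta')$.

Finally, $y$ is near but not middle for at most two children of any parent. Hence the number of graphs containing $y$ at most doubles from one depth to the next, up to an additive $O(\tau/\eta')$. It is therefore $O^*(D/\eta)$. ∎

**Lemma 4.3.** *Let $\delta\le1/\kappa$. Let $M$ be the distance function on $k\le\rho^\ell$ ordered terminals that satisfies (1) for both directions of the order. Assume distinct terminals are at distance at least $1/\delta$. Suppose $H$ is sound and $d_H\le(1+\delta)M$ whenever $M\le\kappa R$.*

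*Then we can compute a sound collection of stars that gives length at most $(1+\kappa\delta)M$ to all source–target pairs with $M\le R$. Its size is $O^*(k/\delta)$, and the time is $O^*(|H|/\delta^2)$.*

*Proof.* We treat pairs $i<j$; the others are symmetric. For each power of two $D\in[1/\delta,2R)$, put $\eta=\lceil117^\ell\delta D\rceil$. Then $H$ is $(117^\ell D,\eta)$-faithful, and $5^\ell\eta\le2\cdot585^\ell\delta D\le D$. Lemma 4.2 gives $(9^\ell D,5^\ell\eta)$-faithful graphs $H_P$.

For each child $g$ of $P$, take the sources in $g$ as rows. Take the later targets in $P$, in reverse order, as columns. This matrix is Monge by (1), so we can apply Lemma 4.1 to it using $H_P$. Every pair lies in one such matrix. An entry $m\in(D/2,D]$ receives error at most $9\cdot5^\ell\eta\le\kappa\delta m$. ∎

Taking $R$ to be the largest distance proves Theorem 1.3; neither lemma depends on $\varepsilon$.

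### 4.3 The Two-Hole Case

From now on $1/Z\le\delta\le1/\kappa$. Let $A$ be an annulus glued from disks. Let $H$ be the union of $\delta$-emulators of those disks and the arcs of the newly glued edges.

Any path across $A$ can be rerouted along the boundaries of the disks. So the newly glued edges contain a simple path that joins the two boundary cycles and meets them only at its ends. We fix one and call it the *slit*.

Give *winding* $+1$ to the arcs dual to the steps of the slit, $-1$ to their opposites, and $0$ to all other arcs of $A^*$ and $H$. Write $w(Q)$ for the total winding of a walk $Q$. Walks between ports can be translated from $H$ to $A^*$ without increasing their length, and from $A^*$ to $H$ at the cost of a factor $1+\delta$. Both translations preserve winding. The same holds for closed walks of nonzero winding.

A simple path $Q$ between ports of $A^*$ is *$\lambda$-tight*, for $|\lambda|\ge1$, if two conditions hold. First, $\operatorname{len}(Q)\le|\lambda|$. Second, $Q$ minimizes $\operatorname{len}-\lambda w$ among all walks with the same ends.

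**Lemma 4.4.** *If $A$ has $k$ ports, then in $O^*(|H|)$ time we can compute the following graphs of size $O^*(k)$.*

1. *A $\kappa\delta$-emulator of $A$.*
2. *A "tagged" emulator, whose arcs carry integer windings. Each of its port-to-port walks is matched by a walk in $A^*$ with the same ends, the same winding, and no greater length. Each $\lambda$-tight path of $A^*$, for any polynomially bounded $\lambda$, is matched by a walk in it with the same ends and winding that is longer by a factor of at most $1+\kappa\delta$.*

We prove this after two claims. The *cyclic cover* of $A^*$ has vertices $(v,w)$ for $w\in\mathbb Z$, and each arc changes the second coordinate by its winding. It is an infinite plane strip whose two sides carry the lifts of the two boundary cycles. Order the lifted ports along one side and then back along the other. Their distances then satisfy (1). The cover of $H$ is defined in the same way.

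Fix a source boundary and a target boundary, possibly equal. For a positive integer $\mu$, put $R=\lceil6/\delta\rceil\mu$. Suppose $H$ has no negative cycle under the lengths $\operatorname{len}-\mu w$. Let $\varphi(v)$ be the distance from the source boundary to $v$ under these lengths. Let $\Phi$ be the minimum of $\varphi$ on the target boundary.

**Claim 4.5.** *In $O^*(|H|)$ time we can compute tagged stars of size $O^*(k)$ that satisfy the first requirement in item 2. They match, within a factor $1+\kappa\delta$, every source-to-target walk $Q$ of $A^*$ with*
$$\operatorname{len}(Q)\le R\qquad\text{and}\qquad-\mu\,w(Q)\le\Phi+R.$$

*Proof.* Compute $\varphi$ by Theorem 3.1. A walk $Q$ as in the claim has a counterpart in $H$ of length at most $2R$. So its winding lies in
$$W=\{w:\Phi-2R\le-\mu w\le\Phi+R\}.$$
In the cover, use the sources $(i,0)$ and the targets $(j,w)$ with $w\in W$.

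Consider a walk in $H$ from a source port to a target port, of length at most $2\kappa R$ and winding $w\in W$. Suppose a prefix ends at $v$ and has winding $w'$. The definition of $\varphi(v)$ gives
$$-\mu w'\ge\varphi(v)-2\kappa R.$$
Now replace the prefix by a walk attaining $\varphi(v)$. This gives $\Phi\le\varphi(v)+2\kappa R-\mu(w-w')$, and hence
$$-\mu w'\le\varphi(v)+2\kappa R+R.$$

So we may restrict the cover of $H$ to the terminals and the vertices $(v,w')$ with $|\mu w'+\varphi(v)|\le3\kappa R$. This leaves $O(\kappa/\delta)$ copies of each vertex, and the resulting graph satisfies the hypothesis of Lemma 4.3. Apply that lemma. Turn each output arc into $(j,w)$ into an arc into $j$ with winding $w$. ∎

Now let the two boundaries be different. Let $f_{ij}(w)$ be the distance from $(i,0)$ to $(j,w)$ in the cover of $A^*$. Define the *slopes* $s_{ij}(w)=f_{ij}(w+1)-f_{ij}(w)$. Index $0$ denotes the first port after the slit on either boundary.

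**Claim 4.6.** *For all source ports $i,i'$ and target ports $j,j'$:*

- (a) *$s_{ij}(w)\le s_{i'j'}(w')$ whenever $w'\ge w+2$.*
- (b) *$|f_{ij}(w)+f_{i'j'}(w)-f_{ij'}(w)-f_{i'j}(w)|\le s_{00}(w)-s_{00}(w-1)$.*
- (c) *$d_{A^*}(i,j)+d_{A^*}(i',j')\le f_{ij'}(w)+f_{i'j}(w')$ whenever $|w-w'|\ge2$.*

*Proof.* Let the two boundaries have $a$ and $b$ ports. Number the lifts on each side by integers, in the direction of increasing winding. The distance $F(x,y)$ across the strip is Monge and satisfies $F(x+a,y+b)=F(x,y)$. Moreover, $f_{ij}(w)=F(i,j+wb)$.

The function
$$s(x,y)=F(x,y+b)-F(x,y)=F(x-a,y)-F(x,y)$$
is nonincreasing in $x$ and nondecreasing in $y$. We have $s_{ij}(w)=s(i,j+wb)$ and $s_{i'j'}(w')=s(i'-a,\,j'+(w'-1)b)$. This proves (a).

In a Monge matrix, the absolute mixed difference of a rectangle is at most that of any rectangle containing it. The right side of (b) is the mixed difference of $[0,a]\times[wb,(w+1)b]$, which proves (b).

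For (c), assume by symmetry that $w\ge w'+2$. Then $i<i'+a$ and $j+(w'+1)b<j'+wb$. Apply the Monge inequality to these two rows and two columns. ∎

*Proof of Lemma 4.4.* The tagged emulator is the union of the stars of Claim 4.5. We take all four ordered pairs of boundaries, both signs of $w$, and all polynomially bounded powers of two $\mu$ for which there is no negative cycle.

*Tight paths.* Let $Q$ be $\lambda$-tight, with $\lambda>0$ by symmetry. Choose $\mu\in(\lambda/2,\lambda]$. Tightness and strong connectivity exclude negative cycles for $\lambda$, and hence for $\mu$. Also $\operatorname{len}(Q)\le2\mu\le R$. It remains to show $-\mu w(Q)\le\Phi+2\mu$.

Suppose first that $Q$ joins ports $i,j$ on different boundaries. Tightness gives $s_{ij}(w(Q))\ge\mu$. By Claim 4.6(a), all slopes from $w(Q)+2$ onwards are at least $\mu$. Since $f\ge0$, every walk across $A^*$ has $\operatorname{len}-\mu w\ge-\mu(w(Q)+2)$. So $\Phi$ obeys the same bound.

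Suppose instead that both ends are on one boundary. A simple path of this kind has $|w|\le1$. Otherwise its lift would meet its own translate, and the path would repeat a vertex. Every walk decomposes into a simple path and cycles, so $\Phi\ge-\mu$. Together with $w(Q)\ge-1$, this gives the bound.

*The ordinary emulator.* It consists of three families of stars.

- Apply Lemma 4.3 directly to $A^*$, once for each boundary. This handles pairs on a common boundary.
- Include all tagged stars, ignoring their tags.
- For each direction across $A$, choose ports $i_0,j_0$ minimizing $d_H(i_0,j_0)$. For each $r\in\mathbb Z_4$, let $a(i)$ be the shortest length of an $i$-$j_0$ walk in $H$ with winding $r+2$ modulo $4$. Let $b(j)$ be the shortest length of an $i_0$-$j$ walk with winding $r$ modulo $4$. Add a star with lengths $a(i)-\lfloor d_H(i_0,j_0)/(1+\delta)\rfloor$ and $b(j)$.

The last family is computed by Dijkstra's algorithm on four copies of $H$. It is sound by Claim 4.6(c).

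Let $i,j$ lie on different boundaries, at distance $m$. Choose a power of two $\mu\in(\delta m/2,\delta m]$. Let $w^*$ be the largest winding at which some slope is negative. It exists by Claim 4.6(a), since $f(w)\to\infty$ as $|w|\to\infty$. By the same claim, every function $f_{i'j'}$ attains its minimum in $\{w^*-1,w^*,w^*+1\}$. There are two cases.

*Case 1: some slope at a winding at most $w^*+3$ exceeds $\mu$.* Then all slopes from $w^*+5$ onwards exceed $\mu$. So every walk across $A^*$ has $\operatorname{len}-\mu w\ge-\mu(w^*+5)$. In particular, there is no negative cycle and $\Phi\ge-\mu(w^*+5)$. Some shortest $i$-$j$ path has winding at least $w^*-1$, and its length is $m\le R$. Claim 4.5 covers it.

*Case 2: all slopes at windings at most $w^*+3$ are at most $\mu$.* Put $w_0=w^*+2$ and $m_0=d_{A^*}(i_0,j_0)\le2m$. Each $f(w_0)$ is within $3\mu$ of the minimum of $f$, and $f(w_0+2)\le f(w_0)+2\mu$. The right side of Claim 4.6(b) at $w_0$ is at most $\mu$. Therefore
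$$f_{ij_0}(w_0+2)+f_{i_0j}(w_0)\le f_{ij}(w_0)+f_{i_0j_0}(w_0)+3\mu\le m+m_0+9\mu.$$
The star for $r\equiv w_0$ gives length at most
$$(1+\delta)(m+m_0+9\mu)-\frac{m_0}{1+\delta}+1\le(1+24\delta)m.\qquad∎$$

## 5 Dynamic All-Pairs $s$-$t$ Min-Cut

### 5.1 Maintaining the Triangulation

A *patch* is a set of triangles that forms a disk when glued along its inner edges.

**Lemma 5.1.** *We can maintain a triangulation $T\supseteq G$ with $O(n)$ triangles so that each insertion or deletion replaces one patch by another with the same boundary. Both patches have $O(\log n)$ triangles, and the update takes polylogarithmic time.*

*Proof.* Inside each face of $G$, place a new vertex beside every edge of its boundary walk and join it to both ends of that edge. Join consecutive new vertices as well. This creates one triangle per boundary edge, one triangle per corner, and an inner polygon.

Triangulate the polygon by a balanced binary tree. Its leaves are all sides of the polygon except one, and its internal nodes are the triangles.

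An insertion splits the polygon at two corners. This takes $O(1)$ splits and joins of balanced trees, which preserve all subtrees except those rooted at $O(\log n)$ nodes. The exceptional nodes form an ancestor-closed set, in which we always include the root. Their triangles and the two corner triangles form a patch, and nothing outside it changes. A deletion is the reverse operation, with the patch read off from the new tree. ∎

### 5.2 The Hierarchy

We maintain a rooted tree of pieces with the following properties.

- The root is the whole sphere, and the leaves are single triangles.
- Each internal node is obtained by gluing some ports of its children.
- Each non-root node is designated as flat or as a ring, and the children of a ring node are flat.

The *weight* of a node is the total number of ports of its children.

**Initialization.** The basic step is the following.

**Lemma 5.2.** *Let $X$ be a disk with $N>\rho$ triangles and $b$ ports. In $O^*(N)$ time we can cut $X$ into disks and annuli with $b+O(\rho^2\sqrt N)$ ports in total. Each part has at most $N/\rho$ triangles. Each annulus comes with a path of length $O(\sqrt N)$ that cuts it into a disk.*

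*Proof.* Add an apex joined to all boundary vertices of $X$.

*Separators.* Start with all triangles of $X$ in one class. While some class has more than $N/\rho$ triangles, split it by Theorem 3.2, with unit weights on that class. Both parts get at least a third of the class, so we use fewer than $3\rho$ cycles. Removing the apex from them leaves connected subgraphs $P_1,P_2,\dots$ of $X$, each with $O(\sqrt N)$ edges.

*Contours.* Run breadth-first search from the apex. For $j\ge1$, consider the edge-connected components of the set of triangles whose vertices all have depth at least $j$. The remaining triangles are edge-connected, because the vertices of depth less than $j$ are connected. Hence each component is a disk bounded by a simple cycle, all of whose vertices have depth $j$.

Let $h=\lceil\sqrt N\rceil$. Select level $1$ and the levels $r,r+h,r+2h,\dots$, where $r\in[2,h+1]$. By averaging, we can choose $r$ so that the cycles at selected levels above $1$ have total length $O(\sqrt N)$. Call the cycles at selected levels *contours*. They form a tree under nesting, with root $\partial X$.

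The *band* of a contour consists of the triangles inside it but not inside any of its children. From any vertex of the band, the search tree leads to the contour in at most $h$ steps.

*Cutting.* For each $P_i$, choose a vertex and a band containing it. Add the search path from this vertex to the contour of that band. Mark that contour and all its ancestors. The marked tree has $O(\rho)$ leaves. Join each marked non-root contour to its parent by a search path, called its *spoke*.

The subgraphs $P_i$, the added paths, the marked contours and the spokes form a connected graph containing $\partial X$. Cutting along it therefore produces disks. Each lies within one class, so it has at most $N/\rho$ triangles.

Now consider a marked contour $C$ such that:

- it has exactly one marked child $C'$;
- its band was not chosen for any $P_i$; and
- neither $C$ nor $C'$ meets any $P_i$.

The only cut inside the annulus between $C$ and $C'$ is the spoke of $C'$. We glue that spoke back and output the annulus.

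It remains to count the other spokes. There are $O(\rho)$ of them below branching contours or chosen bands. Each $P_i$ meets $O(1)$ selected levels, and each level has $O(\rho)$ marked contours. So $O(\rho^2)$ spokes remain cut, which gives the bound on ports. ∎

The children of the root are one triangle and the complementary disk. We apply Lemma 5.2 recursively. Each annulus becomes a ring node whose only child is the cut-open disk. A disk with at most $\rho$ triangles gets its triangles as children.

The tree has depth at most $2\ell$. Since $N$ decreases geometrically, every weight is $O(\rho^2\sqrt n)$. The total weight at each depth is $O(n)$.

A non-root node at depth $h$ stores a $\delta_h$-emulator, where
$$\delta_h=\frac{\varepsilon}{12\kappa^h}\ge\frac1Z.$$
A leaf stores its own dual network. An internal node first derives its components and boundary cycles from those of its children. It then forms the union of their emulators and its newly glued arcs. It applies Lemma 4.3 to each disk component and Lemma 4.4 to each annulus component.

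For an annulus $A$, the node also stores the ends of the slit, the tagged emulator, and two numbers $r_A^+$ and $r_A^-$. Here $r_A^\pm$ is the least positive integer $\lambda$ for which the graph $H$ of Section 4.3 has a negative cycle under $\operatorname{len}\mp\lambda w$. We find it by binary search with Theorem 3.1. If $r$ is the minimum ratio of length to $\pm w$ over closed walks of $A^*$ with $\pm w>0$, then
$$r<r_A^\pm\le(1+\delta_h)r+1.\tag{5}$$

Emulator sizes depend only on the number of ports, so they do not compound from one level to the next. A node is therefore processed in $O^*(\text{weight})$ time, and initialization takes $O^*(n)$ time.

**Handling the updates.** After a capacity change, we recompute the node at which the edge is glued and its ancestors. This takes $O^*(\sqrt n)$ time.

For a patch replacement, let $X$ be the lowest node that contains the patch with all its inner edges glued. Remove the old triangles from all proper descendants of $X$, and discard empty nodes. Make the new triangles children of $X$. The inner edges of the new patch are glued at $X$, and so are those of its boundary edges that were glued below $X$. The surfaces and ports of $X$ and its ancestors keep their topology and cyclic orders.

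**Claim 5.3.** *Flat nodes remain flat, and ring nodes remain rings.*

*Proof.* Let $Y$ be a proper descendant of $X$. By the choice of $X$, the patch is not fully glued in $Y$. So the patch triangles of $Y$ can be removed one at a time, each having a port as a side when it is removed.

The interior of a component of $Y$ is a connected open subset of the sphere. Its number of boundary cycles equals the number of components of its complement. A triangle with a port side touches that complement, so removing it creates no new complementary component. Hence no resulting component has more boundary cycles than the one it came from. ∎

The update changes $O(\ell\log n)$ nodes and increases each weight by $O(\log n)$. We recompute those nodes bottom-up. After every $\lceil\sqrt n\rceil$ insertions and deletions, we rebuild the hierarchy. All weights thus remain $O^*(\sqrt n)$, and the amortized update time is $O^*(\sqrt n)$.

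### 5.3 Answering the Queries: Proof of Theorem 1.1

Choose a triangle at $s$ and a triangle at $t$, and *expand* all their proper ancestors. The unexpanded children of expanded nodes form the *frontier*, which partitions the triangles of $T$. Call an edge *open* if it is glued at an expanded node. There are $O^*(\sqrt n)$ open edges and frontier ports, and both $s$ and $t$ are ends of open edges.

**Choosing $\pi$.** Form a graph from the open edges, with one extra edge representing the slit of each frontier annulus. This graph connects $s$ to $t$. Indeed, any path through a frontier component can be rerouted along its boundary and its slit.

Find a simple $s$-$t$ path in this graph and use it to define $\pi$. Then $\pi$ vanishes inside every frontier disk. Inside a frontier annulus $A$ it equals $\sigma_Aw$ for some $\sigma_A\in\{0,\pm1\}$.

**The query graph.** Let $\mathcal Q$ be the union of the following.

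- The arcs of all open edges, with their labels $\pi$.
- The ordinary emulator of every frontier disk and of every frontier annulus with $\sigma_A=0$, with $\pi=0$.
- For every other frontier annulus, its tagged emulator with $\pi=\sigma_Aw$, together with an isolated loop of length $r_A^{\sigma_A}$ and label $\pi=1$.

This graph has size $O^*(\sqrt n)$. By binary search with Theorem 3.1, find the least positive integer $\Lambda$ for which $\mathcal Q$ has a negative cycle under $\operatorname{len}-\Lambda\pi$. Return $\lfloor\Lambda/S\rfloor$. The query time is $O^*(\sqrt n)$.

**Lower bound.** A closed walk in $\mathcal Q$ that passes through ports is matched by a closed walk in $T^*$ with the same $\pi$ and no greater length. By (5), every added loop has length greater than $\lambda^*$. Thus every closed walk in $\mathcal Q$ has $\operatorname{len}\ge\lambda^*\pi$, and so $\Lambda>\lambda^*$.

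**Upper bound.** Let $C$ be the simple cycle of Lemma 3.3, and put $\delta=\varepsilon/12$.

If $C$ crosses no open edge, it lies inside a frontier annulus with $\sigma_A\ne0$. By (5), the loop of that annulus has length at most $(1+\delta)\lambda^*+1$.

Otherwise, the open edges split $C$ into simple port-to-port paths. Consider one that lies in an annulus with $\sigma_A\ne0$. Its length is at most $\lambda^*$. It also minimizes $\operatorname{len}-\lambda^*\pi$ among walks with the same ends, since a better walk would create a closed walk with $\operatorname{len}<\lambda^*\pi$. So it is $\sigma_A\lambda^*$-tight, and Lemma 4.4 matches it with the same winding. Every other path is matched by an ordinary emulator. Hence $\mathcal Q$ contains a closed walk with $\pi=1$ and length at most $(1+\delta)\lambda^*$.

In both cases $\Lambda\le(1+\delta)\lambda^*+2\le(1+\varepsilon/4)\lambda^*$, where we use $\lambda^*\ge Z$. By Lemma 3.3,
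$$\lambda(s,t)\le\Lambda/S\le(1+\varepsilon/4)\big(\lambda(s,t)+\varepsilon/4\big).$$
If $\lambda(s,t)=0$, the right side is less than $1$ and we return $0$. Otherwise the right side is at most $(1+\varepsilon)\lambda(s,t)$. Together with the time bounds of Section 5.2, this proves Theorem 1.1. ∎

## References

- [Bak94] B. Baker. Approximation algorithms for NP-complete problems on planar graphs. *J. ACM*, 1994.
- [BK09] G. Borradaile and P. Klein. An $O(n\log n)$ algorithm for maximum $st$-flow in a directed planar graph. *J. ACM*, 2009.
- [CGMW18] H.-C. Chang, P. Gawrychowski, S. Mozes and O. Weimann. Near-optimal distance emulator for planar graphs. *ESA*, 2018.
- [CKT22] H.-C. Chang, R. Krauthgamer and Z. Tan. Almost-linear $\varepsilon$-emulators for planar graphs. *STOC*, 2022.
- [DS07] K. Diks and P. Sankowski. Dynamic plane transitive closure. *ESA*, 2007.
- [Eri10] J. Erickson. Maximum flows and parametric shortest paths in planar graphs. *SODA*, 2010.
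- [FGMPP26] A. Filtser, G. Goranci, A. Momeni, N. Patel and M. Probst Gutenberg. Fully dynamic all-pairs min cuts on planar graphs via planar pattern emulators. arXiv:2610.38730.
- [FGPP24] A. Filtser, G. Goranci, N. Patel and M. Probst Gutenberg. Near-optimal $(1+\varepsilon)$-approximate fully-dynamic all-pairs shortest paths in planar graphs. *FOCS*, 2024.
- [FR06] J. Fakcharoenphol and S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. *JCSS*, 2006.
- [GT97] M. Goodrich and R. Tamassia. Dynamic ray shooting and shortest paths in planar subdivisions via balanced geodesic triangulations. *J. Algorithms*, 1997.
- [HJS25] B. Haeupler, Y. Jiang and T. Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. arXiv:2511.08551.
- [INSW11] G. Italiano, Y. Nussbaum, P. Sankowski and C. Wulff-Nilsen. Improved algorithms for min cut and max flow in undirected planar graphs. *STOC*, 2011.
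- [Kar21] A. Karczmarz. Fully dynamic algorithms for minimum weight cycle and related problems. *ICALP*, 2021.
- [Kar24] A. Karczmarz. Max $s,t$-flow oracles and negative cycle detection in planar digraphs. *SODA*, 2024.
- [KMS13] P. Klein, S. Mozes and C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. *STOC*, 2013.
- [KW26] A. Karczmarz and M. Włodarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473.
- [Li25] J. Li. Deterministic padded decompositions and negative-weight shortest paths. arXiv:2511.07859.
- [Mil86] G. Miller. Finding small simple cycle separators for 2-connected planar graphs. *JCSS*, 1986.
- [MN95] G. Miller and J. Naor. Flow in planar graphs with multiple sources and sinks. *SIAM J. Comput.*, 1995.
- [Sub93] S. Subramanian. A fully dynamic data structure for reachability in planar digraphs. *ESA*, 1993.
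- [Tho04] M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM*, 2004.
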